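\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\smallbreakheading}[1]{\par\medskip\noindent\textit{#1}\par\smallskip}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{List Colorings of Complete Hypergraphs and Layer-Rainbow Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a list version of Baranyai's theorem. For every $k\ge3$ and every
sufficiently large $n$ not divisible by $k$, the list chromatic index of the
complete $k$-uniform hypergraph on $n$ vertices equals its chromatic index.
When $k$ divides $n$, the two differ by at most $n^{1/2+o(1)}$. The same bound
holds for the complete $k$-partite $k$-uniform hypergraph with parts of size
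$n$. In particular, an $n\times n\times n$ array can be filled from arbitrary
lists of size $n^2+n^{1/2+o(1)}$ so that no layer repeats a symbol.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{layer-rainbow hypercube} of dimension $k$ and order $n$ is an array
indexed by $[n]^k$, filled with $n^{k-1}$ symbols, in which cells that agree in
some coordinate hold different symbols. For $k=2$ this is a Latin square, and
for $k=3$ it is a layer-rainbow cube. Reading the cells as edges turns such an
array into a one-factorization of the complete $k$-partite $k$-uniform
hypergraph $K^k_{n,\dots,n}$.

The nonpartite counterpart is the theorem of Baranyai \cite{Bar}. The
\emph{chromatic index} $\chi'$ of a hypergraph is the least number of matchings
that partition its edges. Baranyai showed that the complete $k$-uniform
hypergraph satisfies
\[
 \chi'(K_n^k)=\left\lceil \binom nk\Big/\left\lfloor \frac nk\right\rfloor\right\rceil .
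\]

Much of the later work asks how far such colorings can be prescribed.
H\"aggkvist and Hellgren \cite{HH} determined when a one-factorization of
$K_m^k$ extends to one of $K_n^k$. Bahmanian \cite{Bah} proved that a
layer-rainbow cube of order $m$ embeds in one of order $n>m$ exactly when
$n\ge2m$. His proof amalgamates the new vertices, which is possible because the
constraints treat them all alike. In the most general version of the question
there is no such symmetry, and every edge has its own list of permitted colors.
The \emph{list chromatic index} $\chi'_\ell$ is the least $s$ such that,
whenever every edge has a list of $s$ colors, we can choose a color from each
list so that intersecting edges receive different colors. Clearly
$\chi'_\ell\ge\chi'$.

For $k=2$ two results are classical. Galvin \cite{Gal} solved the Dinitz
problem by proving $\chi'_\ell(K_{n,n})=n$. H\"aggkvist and Janssen \cite{HJ}
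proved $\chi'_\ell(K_n)=\chi'(K_n)$ for odd $n$; see \cite{Jaf} for families of
even order. Our main theorem extends the second result to every uniformity, for
large orders.

\begin{theorem}\label{thm:exact}
Let $k\ge3$. If $n$ is sufficiently large and $k\nmid n$, then
\[
 \chi'_\ell(K_n^k)=\chi'(K_n^k)
 =\left\lceil \binom nk\Big/\left\lfloor \frac nk\right\rfloor\right\rceil .
\]
\end{theorem}

For the remaining orders, and for the Dinitz problem in higher dimensions, we
obtain an additive error whose exponent does not depend on $k$.

\begin{theorem}\label{thm:additive}
Let $k\ge3$ be fixed. As $n\to\infty$,
\[
 \chi'_\ell(K^k_{n,\dots,n})\le n^{k-1}+n^{1/2+o(1)},
 \qquad\text{and}\qquad
 \chi'_\ell(K_n^k)\le\binom{n-1}{k-1}+n^{1/2+o(1)}\quad\text{if }k\mid n.
\]
\end{theorem}

We conjecture that both error terms can be removed. We have not been able to
prove this: when a one-factorization exists, lists of size $\chi'$ need not
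leave any vertex a spare color, and our proof uses spare colors at every vertex.

The previous bounds known to us come from general theorems on hypergraphs of
small codegree. Kahn \cite{Kahn} proved a theorem that gives
$\chi'_\ell=(1+o(1))\chi'$ for our hypergraphs. The refinements of Molloy and
Reed \cite{MR} and of Gould and Kelly \cite{GK} leave an additive error
$n^{k-1-c}$ with $0<c<1$. For related exact results, see Cheng, Glock, and Lane
\cite{CGL} on one-factorizations of dense hypergraphs, and Andr\'en,
Casselgren, and Markstr\"om \cite{ACM} on Latin squares with forbidden entries.

Our approach separates the colors that occur in nearly all lists from the
others. A color of the second kind may be needed at every one of a certain set
of vertices, but it has room elsewhere. We group such constraints into classes
by dependent random choice \cite{FS}, meet the capacity of each class by
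discrepancy rounding, and then choose the colors by a nibble followed by short
exchanges. If the colors of the first kind do not make up almost all of the
lists, each of them simply receives one of Baranyai's matchings. Otherwise we
use them last, through Keevash's decomposition theorem \cite{K2}. The encoding
of colors as $(k-1)$-tuples in that step is also taken from \cite{K2}.

\section{Preliminaries}
Throughout, $k\ge3$ and $0<a<1/100$ are fixed, $n$ is large, and $\K$ is
$K_n^k$ or $K^k_{n,\dots,n}$. We write $V$ for its vertex set, $N$ for its
number of edges, and $D=\Theta(n^{k-1})$ for its degree. Thus $|V|D=kN$, and any
two vertices lie in at most $kD/n$ edges. A set of vertices is \emph{balanced}
if its size is divisible by $k$ (for $K_n^k$), or if it meets all parts equally
(for $K^k_{n,\dots,n}$).

In the \emph{divisible case}, where $\K$ is partite or $k\mid n$, we have
$\chi'(\K)=D$ and we let $s=D+\lceil n^{1/2+a}\rceil$. In the \emph{indivisible
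case} we let $s=\chi'(\K)$. Since $a$ is arbitrary, both theorems follow once we
color $\K$ from any lists $L(e)$ of size $s$. We let
\[
 t=s-D,\qquad B=1+\frac{t}{2s},\qquad \sigma=n^{a/10}.
\]
In both cases $n^{1/2+a}\le t=o(s)$ and $BD/s\le1-t/2s$. In the indivisible
case $D/n\le t\le kD/n$.

A \emph{pair} is an edge $e$ together with a color $c\in L(e)$. It occupies the
$k$ \emph{slots} $(v,c)$ with $v\in e$. A \emph{partial coloring} is a set of
pairs no two of which share an edge or a slot. We write $H_c$ for the set of
edges whose lists contain $c$, and $p_v(c)D$ for the number of these through
$v$.

An event holds \emph{with high probability} if it fails with probability
$n^{-\omega(1)}$. We use the inequalities of Chernoff and Freedman, and the
bounded differences inequality for independent variables and for random
permutations; see \cite{McD}. We also use the following bound
\cite[Proposition 1.1]{Cha}. If $X=\sum_i a_{i\pi(i)}$ with $0\le a_{ij}\le1$
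and $\pi$ a uniformly random permutation, then
$\Pr(|X-\E X|\ge u)\le2\exp(-u^2/(4\E X+2u))$.

Suppose that an outcome is determined by $O(\log n)$ rounds of independent fair
signs $\epsilon_i$. A \emph{statistic} is a nonnegative function $X$ of the
outcome with the following property. Given any earlier rounds, the conditional
expectation of $X$ after the next round has the form $X_0+\sum_i\epsilon_ix_i$.
We call the $x_i$ its \emph{coefficients}.

\begin{lemma}[Choosing signs]\label{lem:signs}
Consider polynomially many statistics, where all coefficients of $X$ have
absolute value at most $\mu_X$. Suppose that some of the statistics are
distinguished, and that the coefficients of any one sign in the distinguished
statistics always form a vector of Euclidean length at most $Q$. Then some
outcome satisfies $|\sqrt X-\sqrt{\E X}|\le\sqrt{\mu_X}\log^2n$ for every $X$,
and $|X-\E X|\le Q\log^2n$ for every distinguished $X$.
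\end{lemma}
\begin{proof}
Banaszczyk \cite{Ban} proved that vectors of length at most $1/5$ have a signed
sum in any given convex body of Gaussian measure at least $1/2$. We take the
body to be an intersection of slabs. It follows that, for vectors $v_i$ of
bounded length and polynomially many vectors $z$, there are signs with
$|\langle z,\sum\epsilon_iv_i\rangle|=O(\|z\|\sqrt{\log n})$ for all $z$.

In each round, let $v_i$ consist of the distinguished coefficients of
$\epsilon_i$, divided by $Q$, followed by the $i$th standard basis vector. We
obtain signs for which each distinguished conditional expectation changes by
$O(Q\sqrt{\log n})$, and every conditional expectation changes by
$O(\sqrt{\log n\sum x_i^2})$. As $X\ge0$, we have $\sum|x_i|\le X_0$ and hence
$\sum x_i^2\le\mu_XX_0$. So $\sqrt{X_0}$ changes by $O(\sqrt{\mu_X\log n})$. We
sum over the rounds.
\end{proof}

\begin{lemma}[Weighted nibble]\label{lem:nibble}
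Fix $b>0$. Let a hypergraph have polynomially many edges, each of size between
$2$ and $k+1$, with weights $x(f)\ge0$. Suppose that the total weight is at most
$1+o(1)$ through each vertex and at most $n^{-b}$ through any two vertices.
Given polynomially many functions $\varphi$ from the edges to $[0,1]$, there is
a matching $M$ such that each of them satisfies
\[
 \sum_{f\in M}\varphi(f)=(1+o(1))\sum_fx(f)\varphi(f)\pm n^b .
\]
\end{lemma}
\begin{proof}
We use the following case of a theorem of Ehard, Glock, and Joos
\cite[Theorem 1.2]{EGJ}. Let a hypergraph of fixed uniformity have degrees at
most $d$, codegrees at most $\sqrt d$, and $d^{O(1)}$ edges. Given $d^{O(1)}$
functions from the edges to $[0,1]$, each with total at least $d^{3/2}$, some
matching receives a $(1+o(1))/d$ fraction of every total.

Let $d_0=n^{b/3}$. We make the hypergraph uniform by adding vertices of degree
one. We also add new disjoint edges, of weight at most $n^{-b}$ each and $d_0$
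in total, on which every $\varphi$ equals $1$. Now keep each edge $f$
independently with probability $d_0x(f)$. With high probability the theorem
applies with $d=(1+o(1))d_0$, every $\varphi$ has total
$(1+o(1))d_0\sum x(f)\varphi(f)$, and at most $2d_0^2$ new edges are kept. We
delete the new edges from the matching.
\end{proof}

\begin{lemma}[Disjoint choices]\label{lem:lll}
Suppose that each of finitely many demands has a probability distribution on
sets of at most $r$ resources. If, for every resource, the probabilities with
which the demands use it sum to at most $1/(16r)$, then the demands can choose
pairwise disjoint sets from the supports of their distributions.
\end{lemma}
\begin{proof}
Choose independently, and for any two demands consider the event that their
sets meet. The events involving a given demand have total probability at most
$1/16$. Each event is therefore independent of all others apart from a family of
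total probability at most $1/8$, and the asymmetric local lemma
\cite[Chapter 19]{MRbook} applies.
\end{proof}

Let $P_1,P_2,\dots$ partition $[m]$, and let $Q_1,Q_2,\dots$ be disjoint sets.
The \emph{index} of a subset of $[m]$, or of $\bigcup Q_i$, lists the sizes of
its intersections with the parts. A set $A\subseteq\bigcup Q_i$ is
\emph{partite} if $|A\cap Q_i|\le|P_i|$ for all $i$, and it \emph{has room} in
$Q_i$ if that inequality is strict. A \emph{top set} is a partite set of size
$m$.

Let $R$ be a $k$-uniform hypergraph on $[m]$. The \emph{degree vector} of a set
in a hypergraph counts the edges of each index that contain it. A hypergraph on
$\bigcup Q_i$ is \emph{$R$-divisible} if the degree vector of every set is an
integer combination of degree vectors in $R$ of sets with the same index.

\begin{theorem}[Keevash]\label{thm:keevash}
Let $m=2k-1$. There is $\kappa_0=\kappa_0(k)>0$ for which the following holds
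when $n$ is large and $n/2k\le|Q_i|\le2n$ for all $i$. Let $\Phi$ be a nonempty
family of partite sets, closed under taking subsets. Suppose that whenever
$A\in\Phi$ has room in $Q_i$, we have $A\cup\{v\}\in\Phi$ for all but
$\kappa_0n$ vertices $v\in Q_i$. Let $G^*$ consist of the members of $\Phi$ that
have the index of an edge of $R$. If $G^*$ is $R$-divisible, then it decomposes
into part-respecting copies of $R$ whose vertex sets lie in $\Phi$.
\end{theorem}

This is a special case of the generalized partite theorem in \cite{K2}
(Theorem 7.3 and the theorem following Definition 7.5); see also
\cite[Theorem 5.15]{K3}. That theorem gives a decomposition inside an exactly
adapted labeled complex, provided that $G^*$ is divisible,
$(\omega,h)$-extendable, and $(R,c,\omega)$-regular there. Here $h$ depends only
on $m$, $\omega$ is a small constant, and $c=\omega^{h^{20}}$. We take the
complex of all part-respecting injections with image in $\Phi$. Extendability,
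with $\omega$ depending only on $k$, follows by adding one vertex at a time.
Edges of the same index lie in the same number of copies of $R$, up to a factor
$1+O(\kappa_0)$. By double counting and the divisibility condition for the empty
set, this number does not depend on the index. Equal weights on the copies
therefore give regularity once $\kappa_0$ is small compared with $c$.

Suppose that some top sets are declared \emph{forbidden}, and let $\rho(A)$ be
the proportion of forbidden sets among the top sets containing $A$. For
$0<\kappa<1$, a partite set $A$ is \emph{$\kappa$-clean} if
$\rho(A')\le\kappa^{m+1-|A'|}$ for every $A'\subseteq A$. A clean top set is not
forbidden.

\begin{lemma}[Cleaning]\label{lem:clean}
If $A$ is $\kappa$-clean and has room in $Q_i$, then $A\cup\{v\}$ is
$\kappa$-clean for all but $2^m\kappa|Q_i|$ vertices $v\in Q_i$.
\end{lemma}
\begin{proof}
For $A'\subseteq A$, the average of $\rho(A'\cup\{v\})$ over
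$v\in Q_i\setminus A'$ is $\rho(A')$. We apply Markov's inequality to each $A'$.
\end{proof}

\section{Few nearly full colors}
Fix a small constant $\gamma>0$. A color $c$ is \emph{nearly full} if
$|H_c|>(1-\gamma)N$, and $F$ denotes the set of nearly full colors. Part (a) of
the next proposition proves both theorems when $F$ is not too large. Part (b) is
needed for the other case.

\begin{proposition}[Colors with room]\label{prop:room}
\leavevmode
\begin{enumerate}
\item[(a)] If every edge of $\K$ has a list of size $s$ and
$|F|\le(1-\gamma)s$, then $\K$ can be colored from these lists.
\item[(b)] Let each edge of $\K$ be taken at most three times. Give each copy a
list of at most $s$ colors, with disjoint lists on copies of the same edge, and
suppose that $F=\varnothing$. For each vertex $v$, let at most five sets of
pairs $(e,c)$ with $v\in e$ be given. Then there is a partial coloring with the
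following properties. Every edge whose list has size $s$ is colored. Each color
$c$ is used at most $2|H_c|/D+\gamma n$ times. The number of pairs used from
each given set $P$ lies between $|P|/s-\sigma$ and $B|P|/s+\sigma$. It is at
least $B|P|/s-\sigma$ if all edges occurring in $P$ have lists of size at most
$s/2$.
\end{enumerate}
\end{proposition}

We prove the two parts together; in (a) there are no given sets. We let
$\varepsilon=\gamma/4k$ and $b=a/100k$. In this section, pairs and slots always
have colors outside $F$.

\smallbreakheading{Classes of heavy slots}

A slot $(v,c)$ is \emph{heavy} if $p_v(c)>1-\varepsilon$, and \emph{light}
otherwise. The \emph{pattern} of a pair records which of the given sets contain
it. For a heavy slot $(v,c)$, let $A(v,c)$ be the set of all $(e,\pi)$ such that
$(e,c)$ is a pair of pattern $\pi$ whose only heavy slot is $(v,c)$.

\begin{lemma}[Classes]\label{lem:classes}
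There is a constant $\beta>0$ such that the heavy slots at each vertex $v$ can
be partitioned into at most $n^b$ classes, and any three slots of one class, not
necessarily distinct, satisfy
\[
 |A(v,c)\cap A(v,c')\cap A(v,c'')|\ge\beta D.
\]
\end{lemma}
\begin{proof}
Let $T$ be the set of vertices at which $c$ is heavy. At most
$\varepsilon|V|D=k\varepsilon N$ edges of $\K$ meet $T$ and lie outside $H_c$.
As $c\notin F$, a proportion at least $\gamma-k\varepsilon$ of the edges avoid
$T$. For $v\in T$, the proportion of the edges through $v$ whose other vertices
avoid $T$ is at least as large. Hence
$|A(v,c)|\ge(\gamma-k\varepsilon-\varepsilon)D\ge\gamma D/2$.

Fix $v$. The sets $A(v,c)$ number at most $n^k$, and they lie in a common ground
set of size between $D$ and $3\cdot2^{5k}D$. So each has density at least a
constant $\rho_0>0$. A \emph{trial} samples
$j=\lfloor b\log n/(2\log(1/\rho_0))\rfloor$ independent elements of the ground
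set, and captures the slots $(v,c)$ for which $A(v,c)$ contains them all. A
given slot is captured with probability at least $n^{-b/2}$. A triple violating
the required inequality is captured with probability at most $\beta^j$, which is
at most $n^{-4k}$ if $\beta$ is small. With positive probability,
$\lfloor n^b\rfloor$ independent trials capture every slot and no violating
triple. We assign each slot to the first trial that captures it.
\end{proof}

We identify a class with its set of colors, and call it \emph{large} if it has
at least $n^{3b}$ members. The \emph{type} of a pair consists of its pattern and
the classes of its heavy slots; the type \emph{uses} those classes. An edge $e$
has $O(n^{kb})$ types, and we identify each of them with the set
$\tau\subseteq L(e)$ of colors having that type. A type is \emph{flexible} if it
uses exactly one class $C$, this class is large, and $|\tau|\ge\beta|C|/2$.

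Let $C$ be a large class at $v$, and let $c,c'\in C$. Then
\begin{equation}\label{eq:flex}
 \text{at least $\beta D/2$ edges have a flexible type that uses $C$ and
 contains $c$ and $c'$.}
\end{equation}
Indeed, $S=A(v,c)\cap A(v,c')$ has at most $D$ elements, all on different edges,
and $\sum_{c''\in C}|S\cap A(v,c'')|\ge\beta D|C|$. So at least $\beta D/2$
elements of $S$ lie in at least $\beta|C|/2$ of the sets $A(v,c'')$.

\smallbreakheading{Choosing a type for each edge}

We let $w_0(e,c)=0$ if the type of $(e,c)$ has fewer than $n^{2b}$ colors or
uses a class that is not large. Otherwise we let
\[
 w_0(e,c)=\frac1s\prod_C\Bigl(1-\frac{n^{2b}}{|C|}\Bigr),
\]
where $C$ runs over the classes used by the type. Compared with giving every
pair the weight $1/s$, each edge loses $O(n^{(k+2)b}/s)=o(\sigma/s)$ in total.

Let $z(e)=1-|L(e)\cap F|/s$, so that $z(e)\ge\gamma$ and
$\sum_cw_0(e,c)\le z(e)$. We obtain $w(e,c)$ by multiplying all weights on $e$
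by the largest factor in $[1,B]$ that keeps their sum at most $z(e)$. If
$|L(e)|=s$, then the sum becomes exactly $z(e)$, because $\sigma=o(t)$. In case
(b), the factor is $B$ whenever $|L(e)|\le s/2$.

The weights are constant on each type, and we write $w(e,\tau)$ for their sum
over $\tau$. The load $\lambda(v,c)=\sum_{e\ni v}w(e,c)$ of a slot is at most
$p_v(c)$. If the slot lies in a large class $C$, then
\begin{equation}\label{eq:load}
 \lambda(v,c)\le\Bigl(1-\frac t{2s}\Bigr)\Bigl(1-\frac{n^{2b}}{|C|}\Bigr).
\end{equation}

We now describe a random experiment in two stages. The first stage is needed
only in case (a). Partition $\K$ into $s$ matchings, some possibly empty, and
label them with the colors of $F$ and $s-|F|$ blanks. In each round we pair up
the matchings, and each two paired matchings exchange labels according to a fair
sign. Averaging a vector over a uniformly random maximal pairing at least
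halves, in expectation, its squared distance from the constant vectors. So we
can fix $O(\log n)$ pairings after which every label is on every matching with
probability $1/s\pm n^{-10k}$. We color an edge with the label of its matching
if that label is in its list. Thus $e$ stays uncolored with probability $z(e)$,
up to a negligible error.

In the second stage, each uncolored edge $e$ chooses the type $\tau$ with
probability $w(e,\tau)/z(e)$, and no type with the remaining probability. It
uses one sign in each of $O(\log n)$ rounds. The probabilities are rounded to
within $n^{-10k}$, and those equal to zero stay zero. An edge that chooses a
type is \emph{active}, and its type is denoted $\tau(e)$. Every uncolored edge
with a list of size $s$ is active. An active edge is \emph{flexible} if its type
is.

For a vertex $v$ and a function $0\le f\le\mu$, consider the sum of
$f(e,\tau(e))$ over the active edges through $v$. Its expectation is
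$\sum_{e\ni v}\sum_\tau f(e,\tau)w(e,\tau)$, up to a negligible error. The sum
is a statistic for the second stage. Its conditional expectation after the first
stage is a statistic for the first stage, since it is a sum of one term for each
label, depending only on the position of that label. In both stages the
coefficients are at most $\mu$, because a matching has at most one edge through
$v$.

We apply Lemma~\ref{lem:signs} to each stage in turn. To state the result, let
$g(v,c,u)$, for $u\ne v$, be defined as follows. If $(v,c)$ lies in a large
class $C$, it is $1/|C|$ times the number of active edges through $u$ whose type
uses $C$. Otherwise it is $0$. We obtain an outcome with these properties.
\begin{enumerate}
\item[(T1)] For every slot $(v,c)$, the sum of $1/|\tau(e)|$ over the active
edges $e\ni v$ with $c\in\tau(e)$ is $\lambda(v,c)+o(1)$. The part of this sum
on edges through any other given vertex is at most $n^{-3b/2}$.
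\item[(T2)] For $c,c'$ in a large class $C$, the sum of $1/|\tau(e)|$ over the
flexible edges that use $C$ and have $c,c'\in\tau(e)$ is at least $\beta/3$.
\item[(T3)] We have $g(v,c,u)\le n^{-2b}$ and $\sum_{v\ne u}g(v,c,u)\le k$.
\item[(T4)] A large class $C$ at $v$ is used by at most
$\sum_{c\in C}\lambda(v,c)+t|C|/4s+O(\log^2n)$ active edges.
\item[(T5)] For each given set $P$, the number of active edges whose type lies
in $P$ is $\sum_{(e,c)\in P}w(e,c)+O(\log^2n)$.
\end{enumerate}

For (T1) and (T2) we have $\mu\le n^{-2b}$. The expectation in the second part
of (T1) is $O(1/n)$, and that in (T2) is at least $\beta/2-o(1)$ by
\eqref{eq:flex}. For (T3) we have $\mu\le kn^{-3b}$, and the expectations are
$O(1/n)$ and at most $k-1$.

The counts in (T4) and (T5) are the distinguished statistics. In the second
stage one type contributes to at most $6k$ of them, so $Q=O(1)$. The first stage
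concerns only (T4), and there we multiply the count for $C$ by $s/|C|$. Each
edge then contributes at most $2/\gamma$. There are $O(n^{1+b})$ classes, so
$Q=O(n^{(1+b)/2})$, and $Q\log^2n\le t/4$ as required.

It remains to color every active edge from its type. This finishes (a). By (T5)
and the properties of $w$, it also gives all of (b) except the bound on the use
of each color.

\smallbreakheading{Choosing the colors}

Choose constants $0<\zeta\ll\xi\ll\min\{\beta,\varepsilon\}$, and let
$\alpha=(\varepsilon/4)^{k-1}$. Independently, each slot enters the \emph{first
reserve} with probability $\zeta$. Each light slot instead enters the
\emph{second reserve} with probability $\varepsilon/4$. A pair $(e,c)$ with
$c\in\tau(e)$ is \emph{open} if none of its slots is reserved, and \emph{spare}
if all its light slots are in the second reserve.

We form an auxiliary hypergraph whose vertices are the active edges and the
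unreserved slots. Each open pair $(e,c)$ gives an auxiliary edge consisting of
$e$ and its $k$ slots. Its weight is
\[
 \frac{1}{|\tau(e)|\Pr((e,c)\text{ is open})},
\]
multiplied by $1-\xi$ if $e$ is flexible. For each unreserved slot in a large
class we also add $n$ \emph{idle} edges, each consisting of that slot and a new
vertex. They have equal weights, with total
$y(v,c)=\max\{0,1-\xi-\lambda(v,c)\}$.

With high probability the following statements hold. The first and last follow
from Chernoff's inequality, using $|\tau(e)|\ge n^{2b}$ and (T3). The others
follow from the bounded differences inequality, since by (T1) the squares of the
differences sum to $O(n^{-3b/2})$.
\begin{enumerate}
\item[(R1)] The weight at an active edge $e$ is $1-\xi+o(1)$ if $e$ is flexible,
and $1+o(1)$ otherwise. At least $\zeta^k|\tau(e)|/2$ colors of $\tau(e)$ have
all their slots on $e$ in the first reserve. If $e$ is flexible, at least
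$\alpha|\tau(e)|/2$ of its pairs are spare and have an unreserved heavy slot.
\item[(R2)] The weight at an unreserved light slot is at most
$(1-\varepsilon)/(1-\varepsilon/4-\zeta)+o(1)<1$. At an unreserved slot in a
large class, the open pairs have weight between $\lambda(v,c)-2\xi$ and
$\lambda(v,c)$; the upper bound uses (T2) with $c=c'$. The total weight at such
a slot therefore lies in $[1-3\xi,1]$.
\item[(R3)] Let $c\ne c'$ lie in a large class $C$ at $v$, with $(v,c')$
unreserved. Consider the open pairs $(e',c')$ for which $e'$ is flexible and
uses $C$, and $(e',c)$ is spare. They have total weight at least
$\alpha\beta/4$.
\item[(R4)] Slots in the first reserve contribute at most $\xi$ to each sum
$\sum_vg(v,c,u)$. Each color has at most $\gamma n/2$ reserved slots.
\end{enumerate}

By (T1), the weight through any two auxiliary vertices is at most $n^{-b}$. So
Lemma~\ref{lem:nibble} applies, and the pairs in the resulting matching $M$ form
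a partial coloring. Call a slot in a large class \emph{free} if $M$ does not
cover it. We can require the following.
\begin{enumerate}
\item[(M1)] For every slot $(u,c)$, the sum of $1/|\tau(e)|$ over the uncolored
active edges $e\ni u$ with $c\in\tau(e)$ is at most $2\xi$. The edges that are
not flexible contribute $o(1)$.
\item[(M2)] At most $(1+o(1))\sum_{c\in C}y(v,c)+n^b$ slots of a large class $C$
at $v$ are covered by idle edges.
\item[(M3)] For all $u$ and $c$, the sum of $g(v,c,u)$ over the free slots
$(v,c)$ is at most $5k\xi$.
\item[(M4)] Let $e$ be flexible and use $C$, and let $c\in C$. For at least
$\beta'|C|$ colors $c'$, where $\beta'=\alpha^2\beta^2/20$, the pair $(e,c')$ is
spare and $M$ contains a pair $(e',c')$ such that $e'$ is flexible and uses $C$,
and $(e',c)$ is spare.
\item[(M5)] The matching $M$ uses each color $c$ at most $2|H_c|/D+o(n)$ times.
\end{enumerate}
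For (M1) and (M3) we estimate the covered part of each sum. We multiply its
terms by $n^{2b}/k$ before applying the lemma, so that the additive error
becomes $o(1)$, and we use (R1), (R2), and (R4). For (M4), the auxiliary edges
in question have weight at least $(1-o(1))\alpha^2\beta^2|C|/16$ by (R1) and
(R3), and $|C|\ge n^{3b}$. Finally, (M2) is immediate, and (M5) follows because
the open pairs at $(v,c)$ have weight at most $\tfrac32p_v(c)+o(1)$.

We first color the uncolored active edges that are not flexible. Each is a
demand that chooses uniformly among its pairs with all slots in the first
reserve. By (R1) and (M1), the total probability on each slot is $o(1)$. So
Lemma~\ref{lem:lll} colors them all.

Now let $C$ be a large class at $v$. By \eqref{eq:load} and the definition of
$y$,
\[
 \sum_{c\in C}\bigl(\lambda(v,c)+(1+o(1))y(v,c)\bigr)
 \le|C|-\frac{t|C|}{2s}-\frac{n^{2b}}2 .
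\]
By (T4) and (M2), the active edges using $C$ and the idle edges of $M$ in $C$
together number at most $|C|$. We can therefore give each uncolored edge $e$
using $C$ its own \emph{target}, a free slot $(v,c)$ of $C$ that is still
unoccupied. All these edges are flexible.

For each $c'$ supplied by (M4), we may recolor $e'$ with $c$ and give $e$ the
color $c'$. The resources of this exchange are the slot $(v,c')$, the light
slots of $(e,c')$, and the light slots of $(e',c)$. Let each uncolored edge
choose uniformly among its exchanges. Each exchange has probability at most
$1/(\beta'|C|)\le1/(\beta'|\tau(e)|)$.

By (M1), a slot is used as a slot of some $(e,c')$ with total probability at
most $2\xi/\beta'$. The edge with target $(v,c)$ has at most $|C|g(v,c,u)$
exchanges with $u\in e'$. So by (M3), the slot $(u,c)$ is used as a light slot
of some $(e',c)$ with total probability at most $5k\xi/\beta'$. As $\xi$ is
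small, Lemma~\ref{lem:lll} gives exchanges with disjoint resources. The second
reserve has not been used before, so we can perform all of them.

Every active edge now has a color from its type. Every pair that is used but is
not in $M$ occupies a reserved slot. Hence (M5) and (R4) give the bound on the
use of each color. This proves Proposition~\ref{prop:room}. \qed

\section{Many nearly full colors}
In this section the constants in $O(\cdot)$ depend only on $k$.

\smallbreakheading{Completing a partial coloring}

\begin{lemma}[Completion]\label{lem:complete}
There is $\delta=\delta(k)>0$ with the following property. Let $U\subseteq V$,
let $G$ be a set of edges inside $U$, and let $F$ be a set of $(1\pm\delta)D$
colors. For each $c\in F$, let $Z_c\subseteq U$ be balanced. Suppose that
\begin{enumerate}
\item[(i)] $|V\setminus Z_c|\le\delta n$, and $p_v(c)\ge1-\delta$ for all
$v\in Z_c$;
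\item[(ii)] each $v\in U$ lies in exactly $\deg_G(v)$ of the sets $Z_c$, and
$\deg_G(v)\ge(1-\delta)D$;
\item[(iii)] each edge of $G$ has at least $(1-\delta)|F|$ colors of $F$ in its
list.
\end{enumerate}
Then $G$ can be colored from its lists so that the edges of each color $c\in F$
partition $Z_c$.
\end{lemma}
\begin{proof}
We first apply Lemma~\ref{lem:clean} with $m=k$ and $\kappa=\delta^{1/(k+1)}$.
The top sets are the edges of $\K$ inside $U$, and those outside $G$ are
forbidden. By (ii), every single vertex is clean. By the lemma, all but an
$O(\kappa)$ proportion of the top sets containing a given clean set are clean.

We color the unclean edges of $G$ one at a time. When $e$ receives $c$, we
require $e\subseteq Z_c$, and we then delete $e$ from $G$ and its vertices from
$Z_c$. At each step all but $O(\kappa D)$ colors of $F$ are possible. At most
$O(\sqrt\kappa D)$ colors have been used $\sqrt\kappa\,n$ times, and we avoid
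those. Afterwards the hypotheses hold with some $\eta=O(\sqrt\kappa)$ in place
of $\delta$. Moreover, $G$ now consists of the clean edges, so
\begin{equation}\label{eq:closed}
 \text{if $A\subseteq e\in G$, then all but an $\eta$ proportion of the edges
 inside $U$ containing $A$ lie in $G$.}
\end{equation}

Take new sets $Y_1,\dots,Y_{k-1}$ of size $\lceil|F|^{1/(k-1)}\rceil$, and
inject $F$ at random into $Y=Y_1\times\dots\times Y_{k-1}$. We regard the
elements of $Y$ as $(k-1)$-sets. Let $G^*$ consist of $G$ and all sets
$\{v\}\cup c$ with $v\in Z_c$. By (ii) and concentration, we may assume the
following for every $v\in U$. On each line of $Y$, obtained by fixing all but
one coordinate, all but an $O(\eta)$ proportion of the points $y$ satisfy
$\{v\}\cup y\in G^*$.

Let $R$ have vertex set $[2k-1]$, with edges $[k]$ and
$\{i,k+1,\dots,2k-1\}$ for $i\in[k]$. The vertex $k+j$ forms a part,
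corresponding to $Y_j$. For $K_n^k$ the set $[k]$ is one part, corresponding to
$U$. In the partite case its vertices correspond to the $k$ parts of $U$. The
top sets are now the sets $e\cup y$, with $e$ an edge inside $U$ and $y\in Y$.
We forbid such a set unless $e\in G$ and $y$ is a color $c\in L(e)$ with
$e\subseteq Z_c$.

We have $\rho(e)=O(\eta)$ for $e\in G$, by (ii) and (iii). We have
$\rho(\{v\}\cup c)=O(\eta)$ for $v\in Z_c$, by (i) and (ii). By averaging,
$\rho(A)=O(\eta)$ for every subset $A$ of an edge of $G^*$; here we use
\eqref{eq:closed}, (i), and the property of the lines. So every edge of $G^*$ is
$\kappa'$-clean for some $\kappa'=O(\eta^{1/2k})$. Conversely, a set outside
$G^*$ with the index of an edge of $R$ has $\rho=1$. By Lemma~\ref{lem:clean},
for small $\delta$ the $\kappa'$-clean sets form a family $\Phi$ as in
Theorem~\ref{thm:keevash}, and the hypergraph defined there is $G^*$.

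We check divisibility. For a single vertex $v\in U$, it says that $v$ lies in
$\deg_G(v)$ of the sets $Z_c$, which is (ii). For the empty set, it follows by
summing (ii). For a nonempty subset of a member of $Y$, it holds because each
$Z_c$ is balanced. Any other set lies in edges of at most one index, and the
corresponding degree in $R$ is $1$.

The theorem now decomposes $G^*$ into copies of $R$ on sets $e\cup c$ that are
not forbidden. We give $e$ the color $c$.
\end{proof}

\smallbreakheading{Short lists}

In the indivisible case there may be almost no slack in the total number of
colored edges. The next lemma attains that number without any loss.

\begin{lemma}[Short lists]\label{lem:short}
In the indivisible case, let every edge have a list of $r\le n^{1.01}$ colors.
Then there is a partial coloring of at least $rN/s$ edges in which every vertex
has degree between $r-n^{0.6}$ and $n^{1.7}$.
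\end{lemma}
\begin{proof}
Call a color $c$ \emph{common} if $|H_c|\ge n^{0.1}D$, and \emph{rare}
otherwise. There are at most $n^{1.91}\le s$ common colors. A vertex $v$ is
\emph{strong} for $c$ if $p_v(c)\ge n^{-0.2}$. A pair is \emph{weak} if its
color is rare and none of its vertices is strong for that color.

Partition $\K$ into $s$ matchings, and apply a uniformly random permutation to
the vertices. Assign distinct random matchings to the common colors, and
independent random matchings to the rare colors. A pair $(e,c)$ is
\emph{selected} if $e$ lies in the matching of $c$; this has probability $1/s$.
Independently, we \emph{mark} each weak pair with probability $1/s$. A marked
pair is \emph{isolated} if it shares no edge or slot with a selected pair or
with another marked pair.

With high probability, each rare color has at most $n^{0.6}$ selected or marked
pairs. This follows from the bounded differences inequality for the vertex
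permutation and from Chernoff's inequality. With high probability, each vertex
$v$ also lies in $r\pm n^{0.55}$ selected pairs and at most $n^{1.1}$ marked
pairs. Indeed, the expected number of selected pairs is $rD/s=r-O(n^{0.01})$,
and we can treat the common and the rare colors separately.

Now expose the rare colors one at a time, after the common ones. While $v$ lies
in at most $2n^{1.01}$ selected pairs, the conditional probabilities of
selecting an edge through $v$ that was already selected sum to at most
$2n^{1.01}r/s=O(n^{0.02})$. By Freedman's inequality, with high probability
there are at most $n^{0.5}$ such repetitions at each vertex.

Let $X$ be the number of selected pairs, plus the number of isolated pairs,
minus the number of selected weak pairs that share their edge with another
selected pair. A given weak pair is subtracted with probability at most $r/s^2$.
It is isolated with probability at least $(1-2r/s-2kn^{-0.2})/s$, which is
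larger. Hence $\E X\ge rN/s$. Since $X$ is an integer of polynomial size, the
event $X\ge rN/s$ has probability at least $n^{-O(1)}$. We fix an outcome in
which it holds together with all the events above.

We keep the isolated pairs. On each edge with a selected pair we keep one such
pair, choosing the common color if there is one. This discards $O(n^{1.5})$
pairs, all with rare colors. We replace each discarded pair $(e,c)$ that is not
weak, as follows. Take a vertex $v\in e$ that is strong for $c$. We give the
color $c$ to an uncolored edge of $H_c$ through $v$ that avoids all other
vertices of the selected, marked, and replacement pairs of color $c$. The number
of choices is at least
\[
 n^{-0.2}D-O(n^{1.5})-O(n^{0.6}D/n)>0 .
\]
The resulting partial coloring has at least $X$ edges, and its degrees are as
claimed.
\end{proof}

\smallbreakheading{Completion of the proofs}

\begin{proof}[Proof of Theorems~\ref{thm:exact} and~\ref{thm:additive}]
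Take $\delta$ from Lemma~\ref{lem:complete}, choose $\theta\ll\delta$, and let
$\gamma=\theta^6$. Let $F$ be the set of nearly full colors, and let $K=|F|$. By
Proposition~\ref{prop:room}(a) we may assume that $K>(1-\gamma)s$. Counting
pairs gives $K\le s/(1-\gamma)$.

\emph{The irregular pairs.} We let
\[
 W=\Bigl\{v:\sum_{c\in F}(1-p_v(c))>\theta^2K\Bigr\},\qquad U=V\setminus W,
\]
and for $c\in F$ we let $I_c=W\cup\{v:p_v(c)<1-\theta\}$. By Markov's
inequality, $|I_c|\le\theta^3n$. For $v\in U$, the set
$F_v=\{c\in F:v\notin I_c\}$ has at least $(1-\theta)K$ members. An edge is
\emph{bad} if it meets $W$ or its list omits more than $\theta K$ colors of $F$,
and \emph{good} otherwise. Each vertex of $U$ lies in at most $2\theta D$ bad
edges, and there are $O(\theta^3N)$ bad edges in all.

We define new lists by $\Lambda(e)=L(e)$ for bad $e$, and
\[
 \Lambda(e)=\{c\in L(e):c\notin F\text{ or }e\cap I_c\ne\varnothing\}
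 \qquad\text{for good }e.
\]
Good edges have $|\Lambda(e)|=O(\theta s)$. In the divisible case only, we also
add two \emph{dummy} copies of each edge $e$. We split the set
$\{c\in F\setminus L(e):e\cap I_c\ne\varnothing\}$ between their lists. A color
of $F$ lies in at most $\theta N$ of the new lists, so no color is nearly full
for these lists. The symbols $H_c$ and $p_v(c)$ continue to refer to $L$.

We apply Proposition~\ref{prop:room}(b) to the new lists, with these sets of
pairs at each vertex $v$:
\begin{itemize}
\item $P_1$, the pairs whose edge is not a dummy;
\item $P_2$ and $P_3$, the pairs with a color $c\in F$ such that $v\notin I_c$
and $v\in I_c$, respectively;
\item $P_4$ and $P_5$, the pairs with a color outside $F$ on a good edge and on
a bad edge, respectively.
\end{itemize}
All bad edges are colored. Let $G$ be the set of uncolored edges of $\K$. It
lies inside $U$, and the bound for $P_1$ gives $\deg_G(v)\ge(1-O(\theta))D$ for
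$v\in U$.

For $c\in F$, let $M_c$ be the matching of color $c$, including dummies. It has
at most $3\theta n$ edges. We let
\[
 Z_c=V\setminus(I_c\cup V(M_c)),\qquad u_c=|I_c\setminus V(M_c)|.
\]
The \emph{surplus} $d_v$ of $v\in U$ is the number of sets $Z_c$ containing $v$,
minus $\deg_G(v)$. It is at most $O(\theta s)$. Our aim is to delete
$O(\sqrt\theta\,n)$ vertices from each $Z_c$ so that all these sets become
balanced and all surpluses become zero. Lemma~\ref{lem:complete} then colors
$G$, and after discarding the dummies we have a coloring of $\K$.

Let $q_v$ count the choices of an edge $e\ni v$ of $\K$ and a color
$c\in F\setminus L(e)$ with $e\cap I_c=\varnothing$. At $v$ there are $sD-|P_1|$
original pairs that were omitted from $\Lambda$, and all have colors in $F_v$.
Thus
\[
 (sD-|P_1|)+|P_2|+q_v\le|F_v|D,
\]
with equality in the divisible case. Now $d_v$ equals $|F_v|-D$, plus the number
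of pairs used from $P_1$, minus the number used from $P_2$. Therefore
\begin{equation}\label{eq:lower}
 d_v\ge|F_v|-D+\frac{|P_1|}s-\frac{B|P_2|}s-2\sigma
 \ge|F_v|\Bigl(1-\frac{BD}s\Bigr)+\frac{q_v}s-2\sigma\ge\frac{q_v}s+\frac t3 .
\end{equation}
In the divisible case the opposite bounds give
\begin{equation}\label{eq:upper}
 d_v\le|F_v|-D+\frac{B|P_1|}s-\frac{|P_2|}s+2\sigma\le\frac{q_v}s+2t .
\end{equation}

We shall use the following observation. While all surpluses are nonnegative, any
edge inside $U$ is contained in all but $O(\theta s)$ of the sets $Z_c$. The
total surplus is $O(\theta sn)$. So whenever we wish to delete an edge from one
of the sets, we can choose a set that has lost fewer than $\sqrt\theta\,n$ edges
so far.

\emph{The divisible case.} If $v\in I_c$, then $c$ occurs on some copy of every
edge through $v$. The bound for $P_3$ therefore gives
\[
 \sum_{c\in F}u_c\le\frac ts\sum_{c\in F}|I_c|+\sigma|V|\le\theta^2tn .
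\]
Since $V\setminus V(M_c)$ is balanced, we can balance $Z_c$ by deleting at most
$(k-1)u_c$ vertices. We do this greedily, deleting no vertex more than $t/6$
times. Only $O(\theta^2n)$ vertices ever reach this limit, so it is possible.
Now $d_v\ge q_v/s+t/6$ for every $v\in U$.

We claim that $(d_v)$ is the degree sequence of a multiset of edges inside $U$.
In the partite case, the surpluses have the same sum in every part, and this
suffices. For $K_n^k$, their sum is divisible by $k$. Each choice counted by
$q_v$ is counted by $q_u$ for all $k$ vertices $u$ of its edge, so
\eqref{eq:upper} gives
\[
 \sum_{u\in U}d_u\ge\frac{kq_v}s+\frac{|U|t}6\ge kd_v\qquad\text{for every }v\in U.
\]
Repeatedly taking $k$ vertices of largest remaining surplus then proves the
claim. We delete the edges of this multiset from the sets $Z_c$, using the
observation above. This proves Theorem~\ref{thm:additive}.

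\emph{The indivisible case.} Let $\nu=\lfloor n/k\rfloor$, so that
$\nu\ge N/s$. We first arrange that
\begin{equation}\label{eq:capacity}
 \sum_{c\in F}\bigl\lfloor|Z_c|/k\bigr\rfloor\ge|G| .
\end{equation}
We let
\[
 \Delta=\frac1s\sum_{c\in F}(N-|H_c|),\qquad
 S=\sum_{c\in F}\sum_{v\in I_c}(1-p_v(c)).
\]
The definitions of $W$ and $I_c$ give $\sum|I_c|\le2S/\theta^2$. Counting the
edges outside $H_c$ that have exactly one vertex in $I_c$ gives
\[
 N-|H_c|\ge\sum_{v\in I_c}(1-p_v(c)-k\theta^3)D,
\]
so $\Delta\ge(1-O(\theta))S$. The bound for $P_3$ now yields
\[
 \sum_{c\in F}u_c\le S+\frac ts\sum_{c\in F}|I_c|+\sigma n\le\frac43\Delta+\sigma n .
\]
Because $k\nmid n$,
\[
 |M_c|+\bigl\lfloor|Z_c|/k\bigr\rfloor=\bigl\lfloor(n-u_c)/k\bigr\rfloor
 \ge\nu-\bigl\lceil(u_c-1)/k\bigr\rceil\ge\nu-u_c/2 .
\]
Every list has at least $s-K$ colors outside $F$, and at least half of the edges
are good. By the bounds for $P_4$ and $P_5$, the colors outside $F$ are
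therefore used at least
\[
 \frac1s\sum_{c\notin F}|H_c|+\frac{\max\{0,s-K\}}{16k}-\sigma n
\]
times. Also $K\nu\ge KN/s=\Delta+\frac1s\sum_{c\in F}|H_c|$, and
$\sum_c|H_c|=sN$. Adding these estimates, we obtain
\[
 (N-|G|)+\sum_{c\in F}\bigl\lfloor|Z_c|/k\bigr\rfloor
 \ge N+\frac\Delta3+\frac{\max\{0,s-K\}}{16k}-2\sigma n .
\]
Since $\sigma\le n^{0.001}$, this proves \eqref{eq:capacity} unless both
$\Delta$ and $s-K$ are less than $n^{1.005}$.

In that exceptional situation we discard the partial coloring and start again.
Let $F'$ consist of the colors $c\in F$ with $p_v(c)\ge1-\theta$ for all $v$.
Each other color of $F$ contributes at least $\theta D/s$ to $\Delta$. So
$r=\max\{0,s-|F'|\}$ is at most $n^{1.01}$. We apply Lemma~\ref{lem:short} to
lists of $r$ colors taken from $L(e)\setminus F'$.

At most $n^{1.01}$ edges omit more than $\theta K$ colors of $F$. We greedily
color those that are still uncolored, using distinct colors from their lists.
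Let $G$ be the set of remaining edges and $U=V$. For $c\in F'$, let $Z_c$ be the
set of vertices not covered by the color $c$. Every surplus is at least
\[
 |F'|-D+r-n^{0.6}\ge t-n^{0.6}\ge t/3 .
\]
Moreover, $|F'|\nu+rN/s\ge N$, which gives \eqref{eq:capacity} for $F'$. We
rename $F'$ as $F$.

In either situation we now have \eqref{eq:capacity}, and $d_v\ge t/3$ for all
$v\in U$. Also $|V\setminus Z_c|=O(\theta n)$ and
$\deg_G(v)\ge(1-O(\theta))D$. Let $r_c$ be the remainder of $|Z_c|$ modulo $k$.
As $\sum d_v=\sum|Z_c|-k|G|$, we have $\sum d_v\ge\sum r_c$, and the two sums
are congruent modulo $k$.

While this inequality is strict and there are $k$ vertices with
$d_v\ge t/3+1$, we delete those $k$ vertices from one of the sets, using the
observation above. When we stop, either the sums are equal or
\[
 \sum d_v\le n(t/3+1)+O(\theta s)\le k|F| .
\]
In the second event we add $k$ to suitably many of the $r_c$. Thus we may assume
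that $\sum d_v=\sum r_c$, with every $r_c<2k$ and every $d_v\ge t/3$.

It remains to delete exactly $r_c$ vertices from each $Z_c$, with each $v$
deleted exactly $d_v$ times. Take a largest collection of deletions that exceeds
none of these numbers. Suppose that it falls short at a color $c$, and hence
also at a vertex $v$. At least $n/2$ vertices $u$ remain in $Z_c$. By
maximality, each has been deleted $d_u\ge t/3\ge D/3n$ times. These deletions
involve at least $D/12k$ colors. The vertex $v$ remains in all but
$O(\theta s)$ of the sets, so it remains in $Z_{c'}$ for one of these colors
$c'$. Let $u$ be a vertex that remains in $Z_c$ and was deleted from $Z_{c'}$.
We restore $u$ to $Z_{c'}$, delete $v$ from $Z_{c'}$, and delete $u$ from $Z_c$.
This contradicts maximality.

All sets $Z_c$ are now balanced and all surpluses are zero.
Lemma~\ref{lem:complete} colors $G$, which proves Theorem~\ref{thm:exact}.
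\end{proof}

\begin{thebibliography}{99}

\bibitem{ACM} L.~J. Andr\'en, C.~J. Casselgren, and K. Markstr\"om,
\emph{Restricted completion of sparse partial Latin squares}, Combin. Probab.
Comput. \textbf{28} (2019), 675--695.

\bibitem{Bah} A. Bahmanian, \emph{Sharp embeddings of layer-rainbow cubes and
orthogonal pairs}, arXiv preprint, 2022.

\bibitem{Ban} W. Banaszczyk, \emph{Balancing vectors and Gaussian measures of
$n$-dimensional convex bodies}, Random Structures Algorithms \textbf{12}
(1998), 351--360.

\bibitem{Bar} Zs. Baranyai, \emph{On the factorization of the complete uniform
hypergraph}, Infinite and finite sets, Vol.~I, Colloq. Math. Soc. J\'anos
Bolyai, vol.~10, North-Holland, 1975, pp.~91--108.

\bibitem{Cha} S. Chatterjee, \emph{Stein's method for concentration
inequalities}, Probab. Theory Related Fields \textbf{138} (2007), 305--321.

\bibitem{CGL} Y. Cheng, S. Glock, and A. Lane, \emph{On the factorization of
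Dirac hypergraphs}, arXiv:2611.27781.

\bibitem{EGJ} S. Ehard, S. Glock, and F. Joos, \emph{Pseudorandom hypergraph
matchings}, Combin. Probab. Comput. \textbf{29} (2020), 868--885.

\bibitem{FS} J. Fox and B. Sudakov, \emph{Dependent random choice}, Random
Structures Algorithms \textbf{38} (2011), 68--99.

\bibitem{Gal} F. Galvin, \emph{The list chromatic index of a bipartite
multigraph}, J. Combin. Theory Ser. B \textbf{63} (1995), 153--158.

\bibitem{GK} S. Gould and T. Kelly, \emph{Advancing the R\"odl nibble: new
bounds on matchings and the list chromatic index of hypergraphs},
arXiv:2511.11375.

\bibitem{HH} R. H\"aggkvist and T. Hellgren, \emph{Extensions of
edge-colourings in hypergraphs I}, Combinatorics, Paul Erd\H{o}s is eighty,
Vol.~1, J\'anos Bolyai Math. Soc., 1993, pp.~215--238.

\bibitem{HJ} R. H\"aggkvist and J. Janssen, \emph{New bounds on the
list-chromatic index of the complete graph and other simple graphs}, Combin.
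Probab. Comput. \textbf{6} (1997), 295--313.

\bibitem{Jaf} A. Jafari, \emph{The list edge-coloring conjecture for new
infinite families}, arXiv:2608.22895.

\bibitem{Kahn} J. Kahn, \emph{Asymptotically good list-colorings}, J. Combin.
Theory Ser. A \textbf{73} (1996), 1--59.

\bibitem{K2} P. Keevash, \emph{The existence of designs II}, arXiv:1802.05900.

\bibitem{K3} P. Keevash, \emph{Coloured and directed designs},
arXiv:1807.05770.

\bibitem{McD} C. McDiarmid, \emph{Concentration}, Probabilistic methods for
algorithmic discrete mathematics, Springer, 1998, pp.~195--248.

\bibitem{MR} M. Molloy and B. Reed, \emph{Near-optimal list colorings}, Random
Structures Algorithms \textbf{17} (2000), 376--402.

\bibitem{MRbook} M. Molloy and B. Reed, \emph{Graph colouring and the
probabilistic method}, Springer, 2002.

\end{thebibliography}
\end{document}
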